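\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Uniform bounds for competing systems]{Uniform bounds for strongly competing systems without variational structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded solutions of the competition system
$$
\dv A_i(x,Du_i)=\sum_{j\ne i}\beta_{ij}c_{ij}(x)|u_i|^{a-1}u_i|u_j|^b-f_i,\qquad i=1,\dots,k,
$$
which contains the Gross--Pitaevskii system. The operators are of $p$-Laplace type, have measurable coefficients and may depend on $i$. The coefficients $c_{ij}$ are measurable and need not be symmetric. We prove a H\"older estimate that is independent of the rates $\beta_{ij}$. For a common linear operator with H\"older coefficients we prove the optimal, Lipschitz, estimate. The main step is an inequality between the fluxes of two competing subsolutions, which replaces Almgren's monotonicity formula.
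\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section:intro}

\subsection{Background}
Systems of the form
\begin{equation}\label{eq:model}
\Delta u_i=\beta u_i^a\sum_{j\neq i}c_{ij}u_j^b-f_i
\end{equation}
describe densities that separate in space as $\beta\to\infty$. The case $a=b=1$ is the Lotka--Volterra model for competing species. The case $a=1$, $b=2$ is the Gross--Pitaevskii model for mixtures of condensates. The first question about such a system is whether bounded solutions have a modulus of continuity independent of $\beta$.

For Lotka--Volterra interactions, uniform H\"older bounds are due to Conti, Terracini and Verzini \cite{CTV}; see also \cite{CKL,Qui}. There the reaction terms of two species are comparable at every point, and they cancel in linear combinations of the equations.

There is no such cancellation when $b>a$. After the work of Caffarelli--Lin \cite{CL} and Wei--Weth \cite{WW}, uniform H\"older bounds for the Gross--Pitaevskii system were proved by Noris, Tavares, Terracini and Verzini \cite{NTTV}. They were extended in \cite{STTZ} to $b=a+1$, to solutions that change sign, and to groups of components. Soave and Zilio \cite{SZ} proved the Lipschitz bound for positive solutions, and Dias and Tavares \cite{DT} extended it to a common operator with $C^1$ coefficients. Soave and Terracini \cite{ST} obtained H\"older bounds for different operators with constant coefficients.

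In general dimension these results for $b>a$ rely on a domain variation identity, usually in the form of Almgren's formula. This requires a gradient system with differentiable coefficients. As far as we know, the following question has remained open: \emph{do the uniform bounds hold without this structure?} It arises already for \eqref{eq:model} with $a=1$, $b=2$, three components and $c_{ij}\neq c_{ji}$. It arises also for measurable coefficients and for the $p$-Laplacian. We answer it in the affirmative.

Our starting point is an idea of Colombo, Kim and Shahgholian \cite{CKS}, who studied minimizers of $\int|Du^+|^p+|Du^-|^q$. They treat each phase as a subsolution of its own equation, with its own normalization. By harmonic replacement, they show that a phase which is small on a set of definite measure is bounded by its failure to be a solution, however large it may be on a bigger ball. In their problem this failure is controlled by minimality. We have no minimality, and we apply their idea inside the transition layer instead.

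To fix the setting, let $n,k\geq2$, $1<p<\infty$, $\Lambda\geq1$, and
\begin{equation}\label{eq:ab}
0<a\leq b,\qquad a+b>p-1.
\end{equation}
Let $\cA$ be the class of Carath\'eodory vector fields $A(x,\xi)$ such that
$$
|A(x,\xi)|\leq\Lambda|\xi|^{p-1},\qquad (A(x,\xi)-A(x,\eta))\cdot(\xi-\eta)\geq\Lambda^{-1}(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2 .
$$
We consider, in an open set $\Omega\subset\R^n$, the system
\begin{equation}\label{eq:sys}
\dv A_i(x,Du_i)=\sum_{j\ne i}\beta_{ij}c_{ij}(x)|u_i|^{a-1}u_i|u_j|^b-f_i(x),\qquad i=1,\dots,k.
\end{equation}
Here $A_i\in\cA$, $f_i\in L^\infty(\Omega)$, and the $c_{ij}$ are measurable with $\Lambda^{-1}\leq c_{ij}\leq\Lambda$. The rates $\beta_{ij}=\beta_{ji}\geq0$ are arbitrary constants. No relation between $c_{ij}$ and $c_{ji}$ is assumed.

\begin{defn}
A solution is a $k$-tuple of functions $u_i\in W^{1,p}_{loc}(\Omega)\cap L^\infty(\Omega)$, of any sign, that satisfies \eqref{eq:sys} in the sense of distributions.
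\end{defn}

The right-hand sides are bounded, so solutions are continuous. The issue is the dependence on the rates.

\subsection{Main results}

The first result is a De Giorgi--Nash--Moser estimate for \eqref{eq:sys}.

\begin{thm}\label{thm:holder}
There are $\alpha=\alpha(n,p,\Lambda,a,b)\in(0,1)$ and $C=C(n,p,\Lambda,a,b,k)$ such that every solution in $B_2$ satisfies
$$
\max_i\,[u_i]_{C^{0,\alpha}(B_1)}\leq C\max_i\Big(\|u_i\|_{L^\infty(B_2)}+\|f_i\|_{L^\infty(B_2)}^{\frac1{p-1}}\Big).
$$
\end{thm}

For two nonnegative densities, each one can be estimated without any bound on the other, as for the two phases in \cite[Theorem 1.2]{CKS}.

\begin{thm}\label{thm:two}
Let $k=2$ and $f_1=f_2=0$, and allow $\beta_{12},\beta_{21}>0$ to be unrelated. Then every nonnegative solution in $B_2$ satisfies
$$
[u_i]_{C^{0,\alpha}(B_1)}\leq C\|u_i\|_{L^\infty(B_2)},\qquad i=1,2,
$$
where $\alpha\in(0,1)$ and $C$ depend only on $n,p,\Lambda,a,b$.
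\end{thm}

With measurable coefficients only a small exponent can be expected, even when all the rates vanish. For a common operator with H\"older coefficients we obtain the Lipschitz bound. It is optimal, because the limit profile $(x_n^+,x_n^-)$ is not $C^1$.

\begin{thm}\label{thm:lip}
Let $p=2$ and $A_i(x,\xi)=A(x)\xi$ for all $i$, where $A$ is a symmetric matrix with $[A]_{C^{0,\tau}(B_2)}\leq\Lambda$ for some $\tau\in(0,1)$. Then every solution in $B_2$ satisfies
$$
\max_i\|Du_i\|_{L^\infty(B_1)}\leq C\max_i\big(\|u_i\|_{L^\infty(B_2)}+\|f_i\|_{L^\infty(B_2)}\big),
$$
where $C$ depends only on $n,\Lambda,a,b,k,\tau$.
\end{thm}

Compared with the results of \cite{SZ,DT} for $b>a$, this requires neither the symmetry or regularity of $c_{ij}$, nor $b=a+1$, nor a sign for the solutions. The matrix $A$ need not be differentiable, and the rates of different pairs need not be comparable.

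The main difficulty is to rule out that a very small density $v$ absorbs a definite amount of the flux of another density $u$. The absorption $\beta u^av^b$ is not controlled by the equation for $v$ on the set where $u\ll v$. Proposition \ref{prop:flux} shows that its integral is nevertheless small when $\sup v\ll\sup u$. One consequence is that a limit density cannot be segregated from itself. For the symmetric Gross--Pitaevskii system this is due to Dancer, Wang and Zhang \cite{DWZ}.

\begin{cor}\label{cor:limit}
Fix the fields $A_i$ and let $f_i=0$. Every uniformly bounded sequence of solutions in $\Omega$, with $\beta_{ij}\to\infty$ for all $i\neq j$, has a subsequence that converges locally uniformly and in $W^{1,p}_{loc}(\Omega)$. The limit satisfies $u_iu_j=0$ for $i\ne j$. Moreover, $\dv A_i(x,Du_i)=0$ in every open set where all the other components vanish.
\end{cor}

\begin{rem}
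Lemma \ref{lem:compare} and its proof are adapted from \cite[Lemma 3.8]{CKS}. The use of De Giorgi's lemma to make one of two segregated densities decay appears in \cite{CKL,Qui}. Applying the Alt--Caffarelli--Friedman formula \cite{ACF} to truncations, as we do in Section \ref{section:lip}, goes back to Caffarelli's work on a scalar singular perturbation problem \cite{Caf}. The new ingredients are Proposition \ref{prop:flux} and Lemma \ref{lem:double}. For $a=b$ that proposition is immediate, so our contribution concerns mainly the case $b>a$.
\end{rem}

All our estimates are interior ones, and we do not treat exponents outside \eqref{eq:ab}.

\subsection{Outline}
Section \ref{section:basic} collects the properties of subsolutions that we need. Section \ref{section:flux} contains the flux inequality. In Section \ref{section:holder} we deduce Theorems \ref{thm:holder} and \ref{thm:two} and Corollary \ref{cor:limit}. Theorem \ref{thm:lip} is proved in Section \ref{section:lip}.

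\section{Basic Properties}\label{section:basic}

Unless stated otherwise, $c$, $C$ and the exponent $\sigma\geq1$ are positive constants that depend only on $n,p,\Lambda,a,b$ and may change from line to line. We write $p'=p/(p-1)$.

For a constant $F\geq0$, let $\cS_F(\Omega)$ be the set of bounded, continuous, nonnegative $u\in W^{1,p}_{loc}(\Omega)$ such that $\dv A(x,Du)\geq-F$ for some $A\in\cA$. The field $A$ is regarded as given with $u$. We associate with $u$ the Radon measure
$$
\mu_u=\dv A(x,Du)+2F\,dx\geq F\,dx .
$$

\begin{defn}
Two functions $u,v\in\cS_F(\Omega)$, with fields $A$ and $A'$, form a competing pair with parameters $(\beta,F)$ if
$$
\dv A(x,Du)\geq\beta u^av^b-F,\qquad \dv A'(x,Dv)\geq\beta u^bv^a-F .
$$
\end{defn}

For such a pair, $\beta u^av^b\,dx\leq\mu_u$ and $\beta u^bv^a\,dx\leq\mu_v$. The parameter $F$ may always be increased.

\begin{lem}\label{lem:kato}
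Let $(u_i)$ be a solution, with $|f_i|\leq F$ for all $i$. For $i\neq j$, the functions $|u_i|$ and $|u_j|$ form a competing pair with parameters $(\beta_{ij}/\Lambda,F)$. If $A_i(x,\xi)=A(x)\xi$ and $L=\dv(AD\,\cdot\,)$, then for $t\geq0$
\begin{equation}\label{eq:kato}
Lu_i^\pm\geq-F,\qquad L(|u_i|-t)^+\geq\big(\Lambda^{-1}\beta_{ij}|u_i|^a|u_j|^b-F\big)\chi_{\{|u_i|>t\}}.
\end{equation}
\end{lem}

\begin{proof}
Let $g_i$ be the right-hand side of \eqref{eq:sys}. Test with $\pm\phi\min\{(\pm u_i-t)^+/\e,1\}$, where $\phi\geq0$, and let $\e\to0$. This gives
$$
\dv\big(\pm\chi_{\{\pm u_i>t\}}A_i(x,Du_i)\big)\geq\pm\chi_{\{\pm u_i>t\}}\,g_i .
$$
All the assertions follow from these two inequalities and their sum. The field associated with $|u_i|$ is $s(x)A_i(x,s(x)\xi)$, where $s=1$ on $\{u_i\geq0\}$ and $s=-1$ elsewhere.
\end{proof}

The next lemma follows by a change of variables.

\begin{lem}\label{lem:scale}
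If $u\in\cS_F$ and $r,S>0$, then $\tilde u(y)=u(x+ry)/S$ belongs to $\cS_{\tilde F}$, where
$$
\tilde F=r^pS^{1-p}F,\qquad \mu_{\tilde u}(E)=r^{p-n}S^{1-p}\mu_u(x+rE).
$$
If both members of a competing pair are rescaled in this way, they form a competing pair with $\tilde\beta=\beta r^pS^{a+b-p+1}$, and $\beta u^av^b\,dx$ transforms like $\mu_u$. The class of systems \eqref{eq:sys} is invariant in the same way.
\end{lem}

We shall use four classical estimates; see \cite{Tru,Giu}. Let $u\in\cS_F(B_{2r})$ and $e=(Fr^p)^{1/(p-1)}$. The Caccioppoli inequality gives, for $r\leq s<t\leq2r$,
\begin{equation}\label{eq:cacc}
\int_{B_s}|Du|^p\,dx\leq \frac{Cr^n}{(t-s)^p}\Big(\sup_{B_t}u+e\Big)^p .
\end{equation}
Testing $\mu_u$ with a cutoff function then gives
\begin{equation}\label{eq:mass}
\mu_u(B_r)\leq Cr^{n-p}\Big(\sup_{B_{2r}}u+e\Big)^{p-1}.
\end{equation}
The local maximum principle states that, for $t\geq0$ and $q>0$,
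\begin{equation}\label{eq:max}
\sup_{B_r}\,(u-t)^+\leq C_q\Big(\fint_{B_{2r}}\big((u-t)^+\big)^q\,dx\Big)^{1/q}+C_q\,e .
\end{equation}
Finally, if $u\leq M$ in $B_{2r}$, the weak Harnack inequality gives, for some $q_0=q_0(n,p,\Lambda)>0$,
\begin{equation}\label{eq:wh}
\Big(\fint_{B_r}(M-u)^{q_0}\,dx\Big)^{1/q_0}\leq C\Big(M-\sup_{B_r}u+e\Big).
\end{equation}

We now give our version of \cite[Lemma 3.8]{CKS}. The essential feature is that the size of $v$ on the larger ball does not appear on the right-hand side.

\begin{lem}\label{lem:compare}
Let $v\in\cS_F(B_4)$ and $1\leq s<t\leq3$. Suppose that $|\{v\leq K\}\cap B_s|\geq\lambda$ for some $K\geq0$ and $\lambda\in(0,1]$. Then
$$
\sup_{B_s}v\leq\frac{C}{(\lambda(t-s))^{\sigma}}\Big(K+\mu_v(B_t)^{\frac1{p-1}}\Big).
$$
\end{lem}

\begin{proof}
Put $\omega=\mu_v(B_t)^{1/(p-1)}$, so that $F^{1/(p-1)}\leq C\omega$, and put $V(r)=\sup_{B_r}v+\omega$. Fix $s\leq r<r'\leq t$, and let $d=r'-r$ and $B=B_{(r+r')/2}$. Let $h\in v+W^{1,p}_0(B)$ solve $\dv A(x,Dh)=-F$ in $B$, where $A$ is the field of $v$. By comparison, $h\geq v\geq0$.

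Any two points of $B_r$ are joined by a chain of at most $C\log(4/d)$ balls whose doubles lie in $B$. The Harnack inequality for $h+\omega$ along this chain gives
\begin{equation}\label{eq:chain}
V(r)\leq Cd^{-\sigma}\Big(\inf_{B_r}h+\omega\Big)\leq Cd^{-\sigma}(m+K+\omega),\qquad m:=\Big(\inf_{B_r}h-K\Big)^+ .
\end{equation}
The function $z=\min\{h-v,m\}$ belongs to $W^{1,p}_0(B)$ and equals $m$ on a set of measure at least $\lambda$. Hence $\lambda m^p\leq C\int_B|Dz|^p$ by the Poincar\'e inequality. Testing the difference of the equations for $h$ and $v$ with $z$, we obtain
$$
\int_{\{Dz\neq0\}}(|Dh|+|Dv|)^{p-2}|Dz|^2\,dx\leq Cm\,\omega^{p-1}.
$$

If $p\geq2$, it follows that $m\leq C\lambda^{-1/(p-1)}\omega$.

If $p<2$, we test the equation for $h$ with $h-v$ and use \eqref{eq:cacc} to get
$$
\int_B(|Dh|+|Dv|)^p\,dx\leq C\int_B|Dv|^p\,dx+C\omega^p\leq Cd^{-p}V(r')^p .
$$
H\"older's inequality then gives $\lambda m^p\leq C(m\omega^{p-1})^{p/2}(V(r')/d)^{p(2-p)/2}$, that is,
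$$
m\leq C\lambda^{-2/p}d^{p-2}\omega^{p-1}V(r')^{2-p}.
$$

In both cases \eqref{eq:chain} and Young's inequality yield
$$
V(r)\leq\tfrac12V(r')+C(\lambda(r'-r))^{-\sigma}(K+\omega).
$$
Since $V$ is bounded, the iteration lemma \cite[Lemma 6.1]{Giu} removes the first term on the right.
\end{proof}

Write $S(x,r)=\sup_{B_r(x)}u$. After scaling, the lemma shows that every $u\in\cS_F(B_{4R}(x))$ satisfies
\begin{equation}\label{eq:three}
S(x,R)\leq C_0\,S(x,R/2)+C_0\big(R^{p-n}\mu_u(B_{2R}(x))\big)^{\frac1{p-1}},
\end{equation}
with $C_0=C_0(n,p,\Lambda)$.

\section{The Flux Inequality}\label{section:flux}

The purpose of this section is to prove the following estimate.

\begin{prop}\label{prop:flux}
There is $\theta=\theta(n,p,\Lambda,a,b)\in(0,\frac{p-1}2]$ with the following property. Let $(u,v)$ be a competing pair in $B_{2r}$ with parameters $(\beta,F)$, and let $e=(Fr^p)^{1/(p-1)}$. Then
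$$
r^{p-n}\int_{B_r}\beta u^av^b\,dx\leq C\Big(\sup_{B_{2r}}u+e\Big)^{p-1-\theta}\Big(\sup_{B_{2r}}v+e\Big)^{\theta}.
$$
\end{prop}

Around each point we shall look at the radius where diffusion and reaction balance for $u$. If $u$ is doubling at that radius, Lemma \ref{lem:compare} compares the two fluxes. The next lemma shows that the remaining points carry little of $\mu_u$. It concerns a single subsolution. Where measurability is not evident, $\mu_u$ is understood as an outer measure.

\begin{lem}\label{lem:double}
Let $U(r)=U_1r^{-\gamma}$ with $U_1,\gamma>0$. Let $\ell_0\in(0,1]$ and $F\leq1$ satisfy $F\ell_0^p\leq U(\ell_0)^{p-1}$. Let $u\in\cS_F(B_{100})$ with $u\leq1$, and define for $x\in B_1$
$$
\ell(x)=\sup\{r\in(0,\ell_0]:S(x,r)\leq U(r)\}>0 .
$$
Then the following hold, with $C=C(n,p,\Lambda,\gamma)$.
\begin{enumerate}
\item[(i)] If $0<s\leq\ell_0$ and $B$ is a ball of radius $r\geq s$, then
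$$
\mu_u(\{x\in B_1\cap B:\ell(x)\geq s\})\leq Cr^ns^{-p}U(s)^{p-1}.
$$
\item[(ii)] For $N\geq1$, the set $E_N=\{x\in B_1:S(x,8\ell(x))>NU(\ell(x))\}$ satisfies
$$
\mu_u(E_N)\leq CN^{-\frac{p-1}2}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
The function $S(x,\cdot)$ is continuous and nondecreasing, so $S(x,s)\leq U(s)$ whenever $s\leq\ell(x)$. For such $s$ we also have $Fs^p\leq U(s)^{p-1}$. By \eqref{eq:mass},
$$
\mu_u(B_{s/2}(x))\leq Cs^{n-p}U(s)^{p-1}.
$$
The set in (i) is covered by $C(r/s)^n$ such balls, which proves (i).

To prove (ii), fix $m\geq1$ so large that, with $C_0$ as in \eqref{eq:three},
\begin{equation}\label{eq:m}
2^{-m}C_0\leq\frac12,\qquad \frac{p+\gamma(p-1)}{m+\gamma}\leq\frac{p-1}2 .
\end{equation}
By \eqref{eq:mass}, $\mu_u(B_{50})\leq C$. We may therefore assume $N\geq16^m$.

Let $x\in E_N$ and $\ell=\ell(x)$. Choose $R=R(x)\in[\ell,8]$ maximizing $R^{-m}S(x,R)$, and put $T=T(x)=S(x,R)$. Comparison with the radius $8\ell$ gives
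\begin{equation}\label{eq:T}
T>8^{-m}N(R/\ell)^mU(\ell)=8^{-m}N(R/\ell)^{m+\gamma}U(R).
\end{equation}
We claim that $S(x,R/2)\leq2^{-m}T$. If $R/2\geq\ell$, this follows from the choice of $R$. Otherwise $S(x,R/2)\leq U(\ell)\leq 8^mT/N\leq2^{-m}T$. Thus \eqref{eq:three} and \eqref{eq:m} give
\begin{equation}\label{eq:lower}
\mu_u(B_{2R}(x))\geq cR^{n-p}T^{p-1}.
\end{equation}

For integer powers $r$ and $t$ of $2$, let
$$
E(r,t)=\{x\in E_N:\ r\leq R(x)<2r,\ \ t\leq T(x)/U(R(x))<2t\}.
$$
By \eqref{eq:T}, this set is empty unless $r\leq8$ and $2t>8^{-m}N$. Again by \eqref{eq:T}, its points satisfy $\ell\geq s:=r(2t)^{-1/(m+\gamma)}$. Let $x\in E(r,t)$. Using (i) and \eqref{eq:m}, and then \eqref{eq:lower}, we find
$$
\mu_u(E(r,t)\cap B_r(x))\leq Ct^{\frac{p-1}2}r^{n-p}U(r)^{p-1}\leq Ct^{-\frac{p-1}2}\mu_u(B_{4r}(x)).
$$
Summing over a maximal $r$-separated subset of $E(r,t)$, we obtain
\begin{equation}\label{eq:G}
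\mu_u(E(r,t))\leq Ct^{-\frac{p-1}2}\mu_u(G(r,t)),\qquad G(r,t):=\bigcup_{x\in E(r,t)}B_{4r}(x)\subset B_{33}.
\end{equation}

We claim that, for fixed $t$, the sets $G(r,t)$ have bounded overlap. It is enough to consider $r\leq\frac12$. If $z\in B_{4r}(x)$ with $x\in E(r,t)$, then $B_{R(x)}(x)\subset B_{6r}(z)\subset B_{10r}(x)$. Since $10r\in[\ell(x),8]$, the choice of $R(x)$ gives $T(x)\leq S(z,6r)\leq10^mT(x)$. Hence
$$
2^{-\gamma}t\leq\frac{S(z,6r)}{U(r)}\leq2\cdot10^m\,t .
$$
The middle quotient is multiplied by at least $2^\gamma$ when $r$ is doubled. So for given $z$ and $t$ these inequalities hold for at most $C$ values of $r$, as claimed.

We now sum \eqref{eq:G}, first in $r$ and then in $t>8^{-m}N/2$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
If $\sup v\geq\sup u$, the estimate follows from \eqref{eq:mass}. If $\beta=0$ or $v\equiv0$, it is trivial. Otherwise, cover $B_r$ by boundedly many balls of radius $r/100$ centered in $B_r$, and apply Lemma \ref{lem:scale} to each of them with $S=\sup u+e$. After increasing $F$, we are reduced to a competing pair in $B_{100}$ with
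$$
u\leq1,\qquad v\leq\delta,\qquad F=\delta^{p-1},\qquad 0<\delta\leq1,
$$
for which we must prove $\int_{B_1}\beta u^av^b\leq C\delta^\theta$. By \eqref{eq:mass},
\begin{equation}\label{eq:muv}
\mu_v(B_4)\leq C\delta^{p-1}.
\end{equation}
Since $a\leq b$, distinguishing the cases $u\geq v$ and $u<v$ gives
\begin{equation}\label{eq:point}
u^av^b\leq u^bv^a+v^{a+b}.
\end{equation}

Define $U(r)$ by $\beta r^pU(r)^{a+b-p+1}=1$. It has the form required in Lemma \ref{lem:double}, with $\gamma=p/(a+b-p+1)>0$. Let $\e\in(0,1)$ be a small constant, fixed below, and define $\ell_0$ by $\delta\ell_0^{p'}=\e U(\ell_0)$.

If $\ell_0\geq1$, then $\delta\leq U(1)$, so $\beta\delta^{a+b}\leq\delta^{p-1}$. The conclusion then follows from \eqref{eq:muv} and \eqref{eq:point}.

Assume from now on that $\ell_0<1$, and let $N\geq1$. By Lemma \ref{lem:double},
\begin{equation}\label{eq:bad}
\mu_u(\{\ell=\ell_0\}\cup E_N)\leq C\e^{1-p}\delta^{p-1}+CN^{-\frac{p-1}2}.
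\end{equation}
It remains to treat $D=\{x\in B_1:\ell(x)<\ell_0\}\setminus E_N$. We claim that
\begin{equation}\label{eq:micro}
\int_{B_{\ell(x)}(x)}\beta u^av^b\,dy\leq CN^\sigma\mu_v(B_{3\ell(x)}(x))\qquad\text{for }x\in D.
\end{equation}

Let $x\in D$ and $\ell=\ell(x)$. Since $\ell<\ell_0$, we have $S(x,\ell)=U(\ell)$. Rescale both functions about $x$, with $r=\ell$ and $S=U(\ell)$. We obtain a competing pair $(\tilde u,\tilde v)$ with
$$
\tilde\beta=1,\qquad \tilde F\leq\e^{p-1},\qquad \sup_{B_1}\tilde u=1,\qquad \sup_{B_8}\tilde u\leq N .
$$
Put $M=\mu_{\tilde v}(B_3)$. Then \eqref{eq:micro} reads $\int_{B_1}\tilde u^a\tilde v^b\leq CN^\sigma M$. If $M\geq1$, this follows from \eqref{eq:mass} for $\tilde u$. So let $M<1$.

Let $P=\{\tilde u>\frac12\}\cap B_2$. By \eqref{eq:max} with $t=\frac12$ and $q=1$, we have $\frac12\leq CN|P|+C\e$. We fix $\e$ so that the last term is at most $\frac14$. Then $|P|\geq c/N$. Moreover,
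$$
\int_P\tilde v^a\,dy\leq2^b\int_{B_2}\tilde u^b\tilde v^a\,dy\leq2^bM .
$$
Thus $\tilde v\leq(CNM)^{1/a}$ on at least half of $P$. Lemma \ref{lem:compare}, with $s=2$ and $t=3$, yields
$$
\sup_{B_2}\tilde v\leq CN^\sigma\big(M^{\frac1a}+M^{\frac1{p-1}}\big).
$$
Since $M<1$ and $a+b>\max\{a,p-1\}$, it follows that $\tilde v^{a+b}\leq CN^\sigma M$ in $B_2$. Together with \eqref{eq:point}, this proves \eqref{eq:micro}.

By Vitali's lemma, $D$ is covered by balls $B_{\ell_i}(x_i)$, with $x_i\in D$ and $\ell_i=\ell(x_i)$, such that the balls $B_{\ell_i/5}(x_i)$ are disjoint. Suppose that $B_{3\ell_i}(x_i)$ meets $B_{3\ell_j}(x_j)$ and that $\ell_j\leq\ell_i$. Then $B_{\ell_j}(x_j)\subset B_{8\ell_i}(x_i)$, so
$$
U(\ell_j)=S(x_j,\ell_j)\leq NU(\ell_i),\qquad\text{that is,}\qquad \ell_j\geq N^{-1/\gamma}\ell_i .
$$
By comparing volumes, no point lies in more than $CN^{2n/\gamma}$ of the balls $B_{3\ell_i}(x_i)$. We sum \eqref{eq:micro} over $i$ and use \eqref{eq:muv} and \eqref{eq:bad} to arrive at
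$$
\int_{B_1}\beta u^av^b\,dx\leq CN^\sigma\delta^{p-1}+CN^{-\frac{p-1}2}.
$$
The choice $N=\delta^{-(p-1)/(2\sigma)}$ completes the proof.
\end{proof}

\section{H\"older Continuity (Proof of Theorems \ref{thm:holder} and \ref{thm:two})}\label{section:holder}

We first show that each reaction term satisfies a Morrey condition that does not depend on the rate.

\begin{prop}\label{prop:morrey}
There is $\kappa=\kappa(n,p,\Lambda,a,b)\in(0,\frac p2]$ such that every competing pair in $B_2$ with $u,v,F\leq1$ satisfies
\begin{equation}\label{eq:morrey}
\rho^{p-n}\int_{B_\rho}\beta u^av^b\,dx\leq C\rho^\kappa\qquad\text{for }0<\rho\leq1 .
\end{equation}
\end{prop}

\begin{proof}
Set $M_u(r)=\sup_{B_r}u+r^{p'}$, and define $M_v$ in the same way. For $r\leq1$, say that $u$ \emph{fills} $B_r$ if $u>\frac12M_u(2r)$ on more than three quarters of $B_r$.

If $u$ does not fill $B_r$, then \eqref{eq:wh} with $M=M_u(2r)$ gives
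$$
M_u(r)\leq(1-c)M_u(2r)+2r^{p'} .
$$
We always have $M_u(r)\leq M_u(2r)-r^{p'}$. Adding twice this inequality to the previous one, we get
\begin{equation}\label{eq:decay}
M_u(r)\leq(1-c/3)M_u(2r).
\end{equation}
The same holds for $v$.

By \eqref{eq:mass}, we may assume $\rho\leq\frac14$. Consider the radii $r=2^{-j}\in[\sqrt\rho,1]$. Suppose first that both $u$ and $v$ fill $B_r$ for one of them. Then
$$
\beta M_u(2r)^aM_v(2r)^b\,r^n\leq C\mu_u(B_r)\leq Cr^{n-p}.
$$
So $\beta u^av^b\leq Cr^{-p}$ in $B_r$, and the left-hand side of \eqref{eq:morrey} is at most $C(\rho/r)^p\leq C\rho^{p/2}$.

Otherwise, \eqref{eq:decay} holds for $u$ or for $v$ at each of these radii. Since $2\rho\leq\sqrt\rho$, we get $M_u(2\rho)M_v(2\rho)\leq C\rho^{c}$. By Proposition \ref{prop:flux} and $\theta\leq\frac{p-1}{2}$, the left-hand side of \eqref{eq:morrey} is at most $C(M_u(2\rho)M_v(2\rho))^\theta\leq C\rho^{c\theta}$.
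\end{proof}

It is known that a Morrey condition on the data implies H\"older continuity \cite{RZ}. We include the short argument in the form that we need.

\begin{lem}\label{lem:campanato}
Let $A\in\cA$ and $g\in L^\infty(B_2)$. Let $w\in W^{1,p}_{loc}(B_2)$ solve $\dv A(x,Dw)=g$, with $|w|\leq1$. Suppose that, for some $\kappa>0$,
$$
\int_{B_\rho(x)}|g|\,dy\leq C_1\rho^{n-p+\kappa}\qquad\text{for }x\in B_{3/2},\ \rho\leq\tfrac18 .
$$
Then $[w]_{C^{0,\alpha}(B_1)}\leq C$, where $\alpha=\alpha(n,p,\Lambda,\kappa)>0$ and $C$ depends also on $C_1$.
\end{lem}

\begin{proof}
Fix $x\in B_{3/2}$ and let $\Phi(r)=r^{p-n}\int_{B_r(x)}|Dw|^p$. The Caccioppoli inequality gives $\Phi(\frac1{16})\leq C$. For $r\leq\frac1{16}$, let $h\in w+W^{1,p}_0(B_r(x))$ solve $\dv A(y,Dh)=0$. Then $|h|\leq1$ and $\int|Dh|^p\leq C\int|Dw|^p$, both integrals being over $B_r(x)$. Testing with $w-h$ gives
$$
\int_{B_r(x)}(|Dw|+|Dh|)^{p-2}|Dw-Dh|^2\,dy\leq Cr^{n-p+\kappa}.
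$$
By De Giorgi's theorem \cite[Chapter 7]{Giu}, there is $\kappa_1=\kappa_1(n,p,\Lambda)>0$ such that
$$
\int_{B_{sr}(x)}|Dh|^p\,dy\leq Cs^{n-p+\kappa_1}\int_{B_r(x)}|Dh|^p\,dy\qquad\text{for }0<s<1 .
$$
Since $|\xi|^p\leq C|\eta|^p+C(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2$, we obtain
$$
\Phi(sr)\leq C(n,p,\Lambda)s^{\kappa_1}\Phi(r)+Cs^{p-n}r^\kappa .
$$
Fixing $s$ small and iterating, we find $\Phi(r)\leq Cr^{p\alpha}$ for some $\alpha>0$. Morrey's Dirichlet growth theorem gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
By Lemma \ref{lem:scale}, we may assume $|u_i|\leq1$ and $|f_i|\leq1$ for all $i$. Let $x\in B_{3/2}$. By Lemma \ref{lem:kato}, Proposition \ref{prop:morrey} applies to every pair $(|u_i|,|u_j|)$, after $B_{1/2}(x)$ is dilated to $B_2$. Summing over $j$, we see that the right-hand side of \eqref{eq:sys} satisfies the hypothesis of Lemma \ref{lem:campanato} with $C_1=Ck$.
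\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By symmetry it suffices to treat $u=u_1$, and we may assume $u\leq1$. Replacing $u_2$ by $v=\lambda u_2$ changes the rates into $\lambda^{-b}\beta_{12}$ and $\lambda^{p-1-a}\beta_{21}$. Since $b+p-1-a>0$, we can choose $\lambda$ so that they agree. Then $(u,v)$ is a competing pair with $F=0$, and
\begin{equation}\label{eq:exact}
\mu_u\leq\Lambda^2\beta u^av^b\,dx,\qquad \mu_v\leq\Lambda^2\beta u^bv^a\,dx .
\end{equation}
By Lemma \ref{lem:campanato} and a dilation, it is enough to prove \eqref{eq:morrey}, with some $\kappa>0$, for such a pair in $B_4$. We have $u\leq1$, but no bound on $v$. As before, we may assume $\rho\leq\frac14$.

Write $S(r)=\sup_{B_r}u$, and consider the radii $r=4^{-j}\in[\sqrt\rho,1]$. Suppose that, for each of them, $u\leq\frac12S(4r)$ on at least a quarter of $B_r$. Then $S(r)\leq(1-c)S(4r)$ by \eqref{eq:wh}. Hence $S(2\rho)\leq C\rho^c$, and \eqref{eq:morrey} follows from \eqref{eq:mass}.

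Otherwise, choose a radius $r$ for which this fails, and rescale the pair with this $r$ and $S=S(4r)\leq1$. We keep the same notation. Now $u\leq1$ in $B_4$, and $u>\frac12$ on three quarters of $B_1$. Since $\int_{B_1}\beta u^av^b\leq C$, we have $v\leq K:=C\beta^{-1/b}$ on half of $B_1$.

Let $V(s)=\sup_{B_s}v$ and $1\leq s<t\leq2$. Apply Proposition \ref{prop:flux} to the pair $(v,u)$, on balls of radius $(t-s)/4$ that cover $B_{(s+t)/2}$. By \eqref{eq:exact},
$$
\mu_v(B_{(s+t)/2})\leq C(t-s)^{-p}V(t)^{p-1-\theta}.
$$
Lemma \ref{lem:compare} and Young's inequality give
$$
V(s)\leq C(t-s)^{-\sigma}\Big(K+V(t)^{1-\frac\theta{p-1}}\Big)\leq\tfrac12V(t)+C(t-s)^{-\sigma}(K+1),
$$
with a larger $\sigma$ in the last term. By the iteration lemma, $V(1)\leq C(\beta^{-1/b}+1)$.

If $\beta\leq1$, then $\beta u^av^b\leq C$ in $B_1$. If $\beta>1$, then $v\leq C$ in $B_1$, and Proposition \ref{prop:morrey} applies after one more fixed rescaling. In both cases \eqref{eq:morrey} holds for the rescaled pair at the radius $\rho/r\leq\sqrt\rho\leq\frac12$. Scaling back gives \eqref{eq:morrey} with $\kappa/2$ in place of $\kappa$.
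\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
By Theorem \ref{thm:holder} and \eqref{eq:cacc}, a subsequence $u_i^m$ converges to $u_i$ locally uniformly and weakly in $W^{1,p}_{loc}$. By \eqref{eq:mass}, the reaction terms are bounded in $L^1_{loc}$. Hence $u_iu_j=0$. Testing with $\zeta(u_i^m-u_i)$, where $\zeta$ is a cutoff function, gives $\int\zeta A_i(x,Du_i^m)\cdot D(u_i^m-u_i)\to0$. By the monotonicity of $A_i$, the gradients converge strongly in $L^p_{loc}$. In an open set where $u_j=0$ for all $j\neq i$, Proposition \ref{prop:flux} shows that the right-hand side of the $i$-th equation tends to zero in $L^1_{loc}$.
\end{proof}

\section{Lipschitz Continuity (Proof of Theorem \ref{thm:lip})}\label{section:lip}

In this section $p=2$ and $L=\dv(AD\,\cdot\,)$, with $A$ as in Theorem \ref{thm:lip}. Constants may also depend on $k$ and $\tau$. Solutions are of class $C^1$, by Schauder theory.

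We use the almost monotonicity theorem of Caffarelli, Jerison and Kenig \cite{CJK}, in the version for variable coefficients due to Matevosyan and Petrosyan \cite{MP}. It provides $C$ and $r_0>0$, depending only on $n,\Lambda,\tau$, with the following property. If $z_1,z_2\in W^{1,2}(B_1)$ are continuous and nonnegative, with $z_1z_2=0$ and $Lz_i\geq-1$, then
$$
\prod_{i=1}^2\frac1{r^2}\int_{B_r}\frac{|Dz_i|^2}{|x|^{n-2}}\,dx\leq C\Big(1+\|z_1\|_{L^2(B_1)}^2+\|z_2\|_{L^2(B_1)}^2\Big)^2\qquad\text{for }r\leq r_0 .
$$
By scaling, if $0\leq z_i\leq\delta$, $z_1z_2=0$ and $Lz_i\geq-\delta$ in $B_{1/2}$, then
\begin{equation}\label{eq:acf}
\fint_{B_r}|Dz_1|^2\,dx\ \fint_{B_r}|Dz_2|^2\,dx\leq C\delta^4\qquad\text{for }r\leq r_0/2 .
\end{equation}

We also need an elementary Liouville property.

\begin{lem}\label{lem:liouville}
Let $V,Z\geq0$ be Lipschitz subsolutions in $\R^n$ of an elliptic equation $\dv(A_0Du)=0$ with constant coefficients. Suppose that neither vanishes identically, and that $\fint_{B_R}V^aZ^b\to0$ as $R\to\infty$. Then both are unbounded.
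\end{lem}

\begin{proof}
Suppose that $M=\sup Z<\infty$. By \eqref{eq:wh}, the density of $\{Z\leq M/2\}$ in $B_R$ tends to zero. By hypothesis, so does the density of $\{V>t\}$, for each $t>0$. Then \eqref{eq:max} gives
$$
\sup_{B_R}\,(V-t)^+\leq\tfrac14\sup_{B_{2R}}\,(V-t)^+
$$
for all large $R$. Since $V$ grows at most linearly, $V\leq t$. As $t$ is arbitrary, $V\equiv0$, a contradiction. The same argument applies with $V$ and $Z$ interchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
We may assume $|u_i|\leq1$ and $|f_i|\leq1$. Let $d(x)=\frac32-|x|$. Suppose, for a contradiction, that along a sequence of systems and solutions
$$
\Theta:=\max_i\max_{\overline{B_{3/2}}}\,d\,|Du_i|\to\infty .
$$
We omit the index of the sequence, and pass to subsequences without comment. We may assume that the maximum is attained for $i=1$, at a point $x_0$.

\medskip\noindent
\emph{Step 1: Blow-up.} Put $\delta=2/\Theta\to0$ and $w_i(y)=\delta\,u_i(x_0+\frac12d(x_0)y)$. These functions solve a system of the same class in $B_1$, with
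$$
|w_i|\leq\delta,\qquad|f_i|\leq\delta,\qquad|Dw_i|\leq2,\qquad|Dw_1(0)|=1 .
$$
By \eqref{eq:kato}, the pair $w_1^\pm$ satisfies \eqref{eq:acf}. If $w_1(0)=0$, letting $r\to0$ gives $\frac14\leq C\delta^4$, which is false for small $\delta$. After changing the sign of $w_1$ if necessary, we thus have $\rho:=w_1(0)\in(0,\delta]$.

Set $v_i(y)=w_i(\rho y)/\rho$ in $B_{1/\rho}$. From now on $L$ and $\beta_{ij}$ refer to the system solved by the $v_i$. Its source terms are bounded by $F=\rho\delta\to0$, and its matrices converge locally uniformly to a constant matrix $A_0$. Since $v_1(0)=1$ and $|Dv_1|\leq2$, we have $v_1\to V$ locally uniformly in $\R^n$.

We shall use \eqref{eq:acf} in the following form, which follows from the lower semicontinuity of the Dirichlet integral.
\begin{itemize}
\item[($*$)] Let $0\leq z_i\leq\delta/\rho$, $z_1z_2=0$, $|Dz_i|\leq2$ and $Lz_i\geq-F$ in $B_{1/(2\rho)}$. If $z_1$ and $z_2$ converge locally uniformly, then one of the two limits is constant.
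\end{itemize}
Applied to $v_1^\pm$, this shows that $V$ does not change sign. So $V\geq0$.

\medskip\noindent
\emph{Step 2: $V$ is not constant.} We claim that, for each $j\neq1$,
\begin{equation}\label{eq:pot}
\beta_{1j}|v_j|^b\leq C\qquad\text{in }B_{1/8}.
\end{equation}
Since $v_1\geq\frac12$ in $B_{1/4}$, the estimate \eqref{eq:mass} for $|v_1|$ gives $\beta_{1j}\int_{B_{1/4}}|v_j|^b\leq C$. If $\beta_{1j}\leq1$, this and $|Dv_j|\leq2$ imply \eqref{eq:pot}. If $\beta_{1j}>1$, let $t=(2^b\Lambda F/\beta_{1j})^{1/a}$. For small $F$ we have $t\leq1$, so $\beta_{1j}t^b\leq\beta_{1j}t^a\leq C$. By \eqref{eq:kato}, $L(|v_j|-t)^+\geq0$ in $B_{1/4}$. Now \eqref{eq:max} with $q=b$ gives \eqref{eq:pot}.

Thus $Lv_1$ is bounded in $B_{1/8}$, and $v_1\to V$ in $C^1$ near the origin. In particular $|DV(0)|=1$.

A nonnegative entire solution of $\dv(A_0DV)=0$ is constant. Therefore the reaction terms in the equation for $v_1$ cannot all tend to zero in $L^1_{loc}$. So there are $j\neq1$ and fixed $R_1,c_1>0$ such that, with $\beta=\beta_{1j}$,
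\begin{equation}\label{eq:alive}
\int_{B_{R_1}}\beta|v_1|^a|v_j|^b\,dy\geq c_1 .
\end{equation}

\medskip\noindent
\emph{Step 3: The overlap of $v_1$ and $v_j$.} Let $y\in B_{1/(2\rho)}$, and suppose that $m:=\min\{|v_1(y)|,|v_j(y)|\}>0$. Since $m\leq\delta/\rho$, we have $B_{m/2}(y)\subset B_{1/\rho}$ and $Fm\leq1$. Both $|v_1|$ and $|v_j|$ are at least $m/2$ in $B_{m/4}(y)$, and one of them is at most $2m$ in $B_{m/2}(y)$. Applying \eqref{eq:mass} to that one gives $\beta m^{a+b+n}\leq Cm^{n-1}$. Hence
$$
\min\{|v_1|,|v_j|\}\leq h:=C\beta^{-\frac1{a+b+1}}\qquad\text{in }B_{1/(2\rho)} .
$$
By \eqref{eq:kato}, the functions $z_1=(|v_1|-h)^+$ and $z_2=(|v_j|-h)^+$ are therefore admissible in ($*$).

\medskip\noindent
\emph{Step 4: Conclusion.} Suppose first that $\beta\to\infty$. Then $h\to0$, so $z_1\to V$, and $|v_j(0)|\leq h$ eventually. Thus $z_2$ converges to a function that vanishes at the origin. Since $V$ is not constant, ($*$) shows that this function is zero. So $v_j\to0$ locally uniformly. By Proposition \ref{prop:flux} and $F\to0$, the integral in \eqref{eq:alive} tends to zero, a contradiction.

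Suppose now that $\beta\to\beta_0\in[0,\infty)$. By \eqref{eq:pot}, $\beta^{1/b}|v_j|$ converges locally uniformly to a function $Z$ with Lipschitz constant at most $2\beta_0^{1/b}$. Both $V$ and $Z$ are subsolutions for $A_0$, and $Z\not\equiv0$ by \eqref{eq:alive}. Passing to the limit in \eqref{eq:mass} for $|v_1|$ gives
$$
\int_{B_R}V^aZ^b\,dy\leq CR^{n-1}\qquad\text{for }R\geq1 .
$$
By Lemma \ref{lem:liouville}, $V$ and $Z$ are unbounded. In particular $Z$ is not constant, so $\beta_0>0$ and $h$ has a finite limit $h_0$. Then
$$
z_1\to(V-h_0)^+,\qquad z_2\to(\beta_0^{-1/b}Z-h_0)^+ .
$$
Neither limit is constant, which contradicts ($*$).

Hence $\Theta$ is bounded by a constant depending only on $n,\Lambda,a,b,k,\tau$. Since $d\geq\frac12$ in $B_1$, the theorem follows.
\end{proof}

\end{document}
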